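\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem*{thm1}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\A{\mathbb{A}}
\def\T{\mathbb{T}}
\def\E{\mathcal{E}}
\def\W{\mathcal{W}}
\def\cG{\mathcal{G}}
\def\cS{\mathcal{S}}
\def\cA{\mathcal{A}}
\def\m{\mathfrak{m}}
\def\fZ{\mathfrak{Z}}
\def\rb{\overline{\rho}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Fr}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Spf}{Spf}

\begin{document}

\title[Level raising congruences and intersection points]{Level raising congruences lift to intersection points on eigenvarieties}
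\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract}.
Let $C$ be an irreducible component, of arbitrary slope, of the eigenvariety of a definite unitary group $U(n)$. Suppose that $p$ is totally split and that the residual Galois representation of $C$ has large image. We prove that, outside a set of primes $l$ of density zero, $C$ meets a component which is new at $l$ if and only if the mod $p$ level raising congruence holds at $l$. This holds in every rank, at split and inert primes, and at several primes simultaneously. In particular it supplies the points to which the $p$-adic level raising theorem of R.~Zhao for $U(3)$ applies. The main tool is a Phragm\'en--Lindel\"of principle, which also shows that $C$ meets almost every complete intersection of complementary dimension in the Galois deformation space. As an application, congruent Hida families are joined, under local hypotheses, by chains of families which cross in characteristic zero.

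\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $f$ be a weight two eigenform of level $N$ which is not Eisenstein modulo a prime $\mathfrak p$ above $p\geq5$. Ribet \cite{Rib} proved that the congruence
\[a_l(f)^2\equiv(l+1)^2\pmod{\mathfrak p}\]
at a prime $l\nmid Np$ forces $f$ to be congruent to an eigenform which is new at $l$. Bella\"iche and Graftieaux \cite{BG} found an analogue for definite unitary groups in three variables.

In a $p$-adic family the congruence can become an equality. Newton \cite{N1,N2} showed, for definite quaternion algebras, that a point at which this happens lies on both an old and a new component of the eigenvariety; see also Paulin \cite{Pau}. Zhao \cite{Zhao} proved the corresponding statement for $U(3)/\Q$ at an inert prime: a point with $T_l=l(l^3+1)$ which is not very Eisenstein lies on a new component.

These theorems take the point as an input, and do not say when there is one. Examples on Hida families for $GL_2$ were found by computation in \cite{EPW} and \cite{N2}. For $U(3)$ the existence problem is left open in \cite[\S5.2]{Zhao}, where it is proposed to transfer these examples by the symmetric square. I know of no earlier result that produces such points on a prescribed component of positive slope.

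On a given component the mod $p$ congruence is clearly necessary. To prove that it is sufficient one has to show that a certain topologically nilpotent function has a zero. This is not formal, since $p$ and $U_p$ are topologically nilpotent on a component of positive slope and vanish nowhere. We prove that the congruence is nevertheless sufficient for almost all $l$.

To state the results, let $F/F^+$ be a CM extension with $d=[F^+:\Q]$, and let $G$ be a definite unitary group in $n\geq2$ variables for $F/F^+$. Let $p$ split completely in $F$. Write $\E(K)$ for the eigenvariety of tame level $K$, which has dimension $nd$, and $K(l)$ for the level obtained from $K$ by taking an Iwahori subgroup at $l$. A residual representation $\rb$ has \textit{large image} if $p\geq7$, $p\nmid n$, and its image is conjugate to a group between $SL_n(k)$ and $\overline{\F}_p^{\times}GL_n(k)$ for some finite field $k$.

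The level raising congruences come in a few \textit{types}, listed in section \ref{types}. For example:

$\bullet$ At a split prime of norm $q$, the congruence says that two eigenvalues of $\rb(\Fr_l)$ have ratio $q$.

$\bullet$ For $U(3)/\Q$ at an inert prime there are two types, $T_l\equiv l(l^3+1)$ and $T_l\equiv-(l^3+1)$.

Each congruence holds for a set of primes of positive density. Our main result is the following (theorem \ref{main}).

\begin{thm1}
Let $C$ be an irreducible component of $\E(K)$ whose residual representation has large image. For all primes $l$ outside a set of density zero, and each type $\tau$ at $l$, the following are equivalent:

(1) $\rb$ satisfies the level raising congruence of type $\tau$ at $l$;

(2) $C$ meets a component of $\E(K(l))$ which is new at $l$ of type $\tau$.

\noindent Moreover, for $r\leq(n-1)d$ and almost all $r$-tuples of primes satisfying such congruences, a single point of $C$ is an intersection point for all $r$ primes.
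\end{thm1}

The number $(n-1)d$ is the dimension of $C$ modulo twisting. Behind this theorem lies a general statement on the position of $C$ in the deformation space (corollary \ref{bezout}).

\begin{thm1}
Let $C$ be an irreducible component of $\E(K)$ with $\rb$ absolutely irreducible, and let $\m_R$ be the maximal ideal of the universal deformation ring of $\rb$. If $r\leq\dim C$, then Haar-almost every $(f_1,\dots,f_r)\in\m_R^r$ has a common zero on $C$.
\end{thm1}

Since the exceptional set in the main theorem has density zero, the theorem can be combined with any Chebotarev condition on $l$. Together with Ramakrishna's method \cite{Ram} it gives theorem \ref{chain}: under local hypotheses, two congruent Hida families with compatible determinants lie in the same \textit{connected} component of an eigenvariety of higher tame level.

The proof of the main theorem has three steps. First, if $f$ has no zero, then its valuation at a point is an average of its valuations on the boundary of a large affinoid. The same holds for $U_p$, and this shows that the part of the boundary where the slope is large has small mass. Secondly, we average the level raising function over the Galois group. Largeness of the image bounds its mean valuation everywhere, and makes it small near the boundary of weight space. These two steps produce zeros. They follow the pattern of the averaging arguments of Nevanlinna theory, with Arens--Singer measures in place of harmonic measure.

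Thirdly, we must raise the level at such a zero in arbitrary rank. The usual route is Ihara's lemma, which was conjectured in \cite{CHT} and is proved in some cases in \cite{Yang}. We only need it at a \textit{simple} zero, and there it follows from self-duality and multiplicity one. The use of duality in level raising goes back to \cite{Rib} and is central to \cite{BG,N1,Zhao}. Our pairing is a version of the one of W.~Kim and Bella\"iche \cite{Bel}; compare \cite{Wu}. This step uses the endoscopic classification for unitary groups, in the form (G3) of section \ref{galois}.

Section \ref{notions} fixes notation and states the results we quote. Section \ref{sectionihara} proves level raising at simple zeros, and section \ref{zeros} constructs the zeros. Section \ref{applications} contains the main theorem and the application to Hida families.

\section{Eigenvarieties for definite unitary groups}
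\label{notions}

\subsection{basic notations}

Let $G=U(V)$, where $V$ is a totally definite hermitian space of dimension $n\geq2$ for $F/F^+$. Let $p$ be an odd prime which splits completely in $F$, and identify $G(F^+\otimes\Q_p)$ with $GL_n(\Q_p)^d$. We normalize valuations by $\ord p=1$. The coefficient field $L/\Q_p$ is finite, with ring of integers $O$. We enlarge it whenever convenient, and components of eigenvarieties are understood geometrically.

Fix a tame level $K=\prod_{v\nmid p}K_v$. Let $S$ be a finite set of primes of $F^+$, containing those above $p$ and at least one other, outside which $F/F^+$ is unramified and $K_v$ is the stabilizer of a self-dual lattice. For $l\notin S$ choose a basis of this lattice in which $G(F_l^+)$ is either $GL_n(F_l^+)$ or the unitary group of the antidiagonal matrix with entries $1$. Let $I_l\subset K_l$ be the upper triangular Iwahori subgroup, and put $K(l)=K^lI_l$. The idempotent of a compact group $H$ is denoted by $e_H$.

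\subsection{overconvergent forms}

Let $J\subset GL_n(\Z_p)^d$ be the group of matrices which are diagonal modulo $p$. It has a decomposition $J=\overline N_1T_0N_1$ into lower unipotent, diagonal and upper unipotent parts. The weight space $\W$ parametrizes characters of $T_0$.

Let $X\subset\W$ be an affinoid, with character $\kappa$. Choose a principal congruence subgroup of $J$ on whose diagonal part $\kappa$ is analytic. Let $\cA_X$ be the Banach module of functions $a:J\to O(X)$ which are analytic on its cosets and satisfy $a(jtu)=\kappa(t)a(j)$ for $t\in T_0$, $u\in N_1$. The group $J$ acts isometrically on $\cA_X$ by left translation. Restriction to $\overline N_1$ identifies $\cA_X$ with a module of functions in which the polynomials are dense.

Let $\cS_X(K)$ be the module of functions $\phi$ on $G(F^+)\backslash G(\A_f)/K$ such that $\phi_y:j\mapsto\phi(yj)$ lies in $\cA_X$ for all $y$. For diagonal $z$ with $zN_1z^{-1}\subset N_1$, put
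\[(U_z\phi)(y)=\sum_{u\in N_1/zN_1z^{-1}}\phi(yuz).\]
Let $U=U_{z_0}$, where $z_0=\diag(p^{n-1},\dots,p,1)$ in each factor. Then
\begin{equation}\label{Uformula}
(U\phi)_y=\sum_u u\cdot\nu(\phi_{yuz_0}),\qquad (\nu a)(\overline u)=a(z_0^{-1}\overline uz_0)\quad(\overline u\in\overline N_1),
\end{equation}
and $\nu$ is a compact operator on $\cA_X$.

The eigenvariety $\E(K)$ is formed with the $U_z$ and the spherical operators at split primes outside $S$. Using $J$ in place of the Iwahori subgroup does not change the finite slope parts \cite[\S3.4]{Em}. We use the following standard facts; see \cite{Ch}, \cite[Chapter 7]{BC}, \cite{Loe} and \cite[\S3]{BHS}.

(E1) The space $\E(K)$ is reduced and equidimensional of dimension $nd$. The map $(\kappa,U):\E(K)\to\W\times\mathbb G_m$ is finite, and $\ord U\geq0$. If $K'\subset K$, then $\E(K)$ is a union of irreducible components of $\E(K')$.

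(E2) The finite slope forms give a coherent sheaf on $\E(K)$. Its completed stalk $M_x(K)$ is finite free over $\widehat O_{\W,\kappa(x)}$, and the fibre of $M_x(K)$ at $\kappa(x)$ is the generalized eigenspace of $x$. Every component contains an affinoid open in which the points of very regular algebraic weight are Zariski dense. At such a point the generalized eigenspace is classical, and the character by which the $U_z$ act occurs once in the Jacquet module of $\pi_p$ for each automorphic representation $\pi$ that contributes.

\subsection{Galois representations}
\label{galois}

Let $F_S$ be the maximal extension of $F$ unramified outside $S$. Put $\cG=\Gal(F_S/F^+)$ and $\cG_F=\Gal(F_S/F)$. Let $c$ be a complex conjugation and $\varepsilon$ the cyclotomic character. Put $q(g)=\varepsilon(g)^{-1}$, so that $q(\Fr_l)$ is the norm of $l$ for a geometric Frobenius element.

Let $C$ be an irreducible component of $\E(K)$ whose residual representation $\rb$ is absolutely irreducible. The Galois pseudocharacter maps $C$ to the generic fibre of the universal deformation ring $R$ of $\rb$. Let $(\T,\m)$ be the image of $R$ in $O(C)$. It is a complete noetherian local ring, topologically generated over $O$ by the traces of $\rho:\cG_F\to GL_n(\T)$.

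(G1) There is a symmetric matrix $\Xi\in GL_n(\T)$ with
\[\rho(cgc)=\Xi\,{}^t\!\rho(g)^{-1}\,\Xi^{-1}\varepsilon(g)^{1-n}\qquad(g\in\cG_F).\]
See \cite{BC2} for the sign.

(G2) Let $x\in C$, $v|p$ and $1\leq i\leq n$. The $(\varphi,\Gamma)$-module of $\wedge^i\rho_x$ at $v$, over the Robba ring, contains a nonzero common eigenvector of $\varphi$ and $\Gamma=\Z_p^\times$. Up to fixed algebraic characters, the $nd$ resulting characters of $\Gamma$ are the restrictions of $\kappa(x)$ along a fixed basis of the cocharacter lattice. This holds at classical points, and at all points by semicontinuity \cite[\S6.3]{KPX}.

(G3) Let $\pi$ be an automorphic representation of $G$ with $\rho_\pi$ irreducible. Then $\pi$ is tempered and occurs with multiplicity one, and $\rho_\pi$ is pure at the primes not dividing $p$. The representation $\rho_\pi$ determines $\pi_v$ if $v$ splits, or if $v\notin S$ and $\pi_v$ is $K_v$-spherical. If $\pi_l$ is a subquotient of an unramified principal series, then inertia at $l$ acts unipotently, and the Satake parameter of that series is given by $\rho_\pi$ as in section \ref{types}.

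For $n\leq3$, (G3) follows from \cite{Rog} and \cite{Car}. For general $n$ one replaces \cite{Rog} by the classification of \cite{Mok,KMSW,AGIKMS} for generic parameters. The remaining input of that classification, the weighted fundamental lemma, is established in the preprint \cite{HD}. Section \ref{zeros} does not use (G3).

\subsection{old and new components}
\label{types}

Let $l\notin S$ have norm $q$. If $l$ splits, a Satake parameter is a list $\alpha_1,\dots,\alpha_n$. If $l$ is inert, it is a list $\beta_1^{\pm1},\dots,\beta_{\lfloor n/2\rfloor}^{\pm1}$, to which we add $1$ if $n$ is odd. It is \textit{regular} if the $n$ members of the list are distinct. A \textit{type} $\tau$ is one of the following pairs $(R_\tau,q_\tau)$.
\[
\begin{array}{l|c|c}
\tau&R_\tau&q_\tau\\ \hline
\text{split}&\{\alpha_i/\alpha_j:i\neq j\}&q\\
\text{inert I }(n\geq4)&\{\beta_i^{\pm1}\beta_j^{\pm1}:i<j\}&q^2\\
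\text{inert II}&\{\beta_i^{\pm1}\}&q\ (n\text{ even}),\ \ q^2\ (n\text{ odd})\\
\text{inert III }(n\text{ odd})&\{\beta_i^{\pm1}\}&-q
\end{array}
\]
Put
\[f_\tau=\prod_{\gamma\in R_\tau}(1-\gamma/q_\tau).\]
Let $f'_\tau$ be the product of the $f_{\tau'}$ for the other types at $l$ and of the discriminant $\prod_{i\neq j}(1-b_i/b_j)$ of the list $(b_i)$.

Macdonald's function $\mathbf c$ is the product of the factors $1-\gamma/q_\tau$ over all types at $l$ and all positive $\gamma$, divided by a function which is invertible at regular parameters. A regular unramified principal series is irreducible if no $f_\tau$ vanishes \cite[\S3]{Cas}.

We now regard $f_\tau$ as a function on the Galois group. For the split type let $\cG_\tau=\cG_F$, and put $A(g)=B(g)=\rho(g)$. For an inert type let $\cG_\tau=\cG_Fc$, and put
\[A(g)=\rho(gc)\Xi,\qquad B(g)=\varepsilon(g)^{n-1}\rho(g^2)=(-1)^{n-1}A(g)\,{}^t\!A(g)^{-1}.\]
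The last equality follows from (G1). The Satake parameter in (G3) is the list of eigenvalues of $B(\Fr_l)$, up to a common power of $q^{1/2}$ in the split case.

The functions $f_\tau$ and $f_\tau'$ are symmetric. Evaluating them on the eigenvalues of $B(g)$, with $q=q(g)$, gives continuous class functions $\cG_\tau\to\T$ of the form
\[f_\tau(g)=P_\tau(A(g),q(g)),\qquad f_\tau'(g)=P'_\tau(A(g),q(g)).\]
Here $P_\tau$ and $P_\tau'$ are regular functions on $GL_n\times\mathbb G_m$ over $\Z$, unchanged when $A$ is multiplied by a scalar.

We say that $\rb$ satisfies the \textit{level raising congruence of type $\tau$ at $l$} if $f_\tau(\Fr_l)\in\m$. Since $f_\tau(1)=0$ for the split type and $f_\tau(c)=0$ for the inert types, this holds for a set of primes of positive density.

A component of $\E(K(l))$ with residual representation $\rb$ is \textit{new at $l$ of type $\tau$} if $f_\tau(\Fr_l)$ vanishes identically on it. By purity, the Galois representation at each of its classical points is then ramified at $l$. In particular it is not a component of $\E(K)$.

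Finally, let $\fZ$ be the centre of the Iwahori--Hecke algebra at $l$. Apply (G3) and the density of classical points to the eigenvariety formed with $\fZ$ as well. This gives:

(G4) On $M_x(K(l))$, each element of $\fZ$ differs by a nilpotent operator from its value on the Satake parameter defined by $B(\Fr_l)$.

\section{Ihara lemma at a simple zero}
\label{sectionihara}

\subsection{a symmetric pairing}

Let $\sigma$ be the antilinear involution of $V$ which conjugates the coordinates in an orthogonal basis. We define a second antilinear involution $\sigma'$ of $V\otimes\A_f$, also carrying the form to its conjugate. At $v|p$ and at split $v\notin S$, it exchanges the chosen basis with the dual basis. At inert $v\notin S$, it conjugates the coordinates and reverses their order. At the remaining places it is $\sigma$. Put
\[g^\dagger=\sigma'g^{-1}\sigma'.\]
This is an anti-involution of $G(\A_f)$, and it is transposition at $p$ and outside $S$. It induces an anti-involution $T\mapsto T^\dagger$ of tame Hecke algebras, which fixes the spherical operators outside $S$.

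\begin{prop}
\label{pairing}
Let $X\subset\W$ be an affinoid open and let $h\geq0$. There is a nonzero polynomial $\Delta_{X,h}$ in the derivative $d\kappa$ with the following property. Let $K'$ be any neat tame level with $K'^\dagger=K'$, and let $x\in\E(K')$ satisfy
\begin{equation}\label{nondeg}
\kappa(x)\in X,\qquad\ord U(x)\leq h,\qquad\Delta_{X,h}(d\kappa(x))\neq0.
\end{equation}
Then $M_x(K')$ has a perfect symmetric form over $\widehat O_{\W,\kappa(x)}$ such that $\langle Ta,b\rangle=\langle a,T^\dagger b\rangle$ for all tame Hecke operators $T$.
\end{prop}

It will be important that $\Delta_{X,h}$ does not depend on $K'$.

\begin{proof}
Define $\Phi\in\cA_X$ by $\Phi(\overline utu)=\kappa(t)$, and extend it by zero to $GL_n(\Q_p)^d$. It is invariant under transposition. Put
\[\mathbf k(y,y')=\sum_{\gamma\in G(F^+)\sigma}(\Phi\otimes1_{K'})(\sigma'y^{-1}\gamma y').\]
By neatness at most one term is nonzero. Applying $\dagger$ to the argument shows that $\mathbf k$ is symmetric. Replacing $(y,y')$ by $(yg,y'g')$ multiplies the argument by $g^\dagger$ on the left and by $g'$ on the right. Hence $\mathbf k\in\cS_X(K')\widehat\otimes\cS_X(K')$, and $(T\otimes1)\mathbf k=(1\otimes T^\dagger)\mathbf k$ for tame $T$.

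Applying $U_z$ in the second variable replaces $\Phi(g)$ by $\Phi_z(g)=\sum_u\Phi(guz)$. Applying it in the first variable replaces $\Phi(g)$ by $\Phi_z({}^tg)$. The function $\Phi_z$ is supported on $\overline N_1T_0z^{-1}N_1$, where $\Phi_z(\overline utz^{-1}u)=\kappa(t)$. So it is invariant under transposition, and $(U_z\otimes1)\mathbf k=(1\otimes U_z)\mathbf k$.

Near $\kappa=\kappa(x)$ let $P$ be the summand of slope $\leq h$, with projector $pr$. As $pr$ is a limit of polynomials in $U$, we have
\[\mathbf k_P:=(1\otimes pr)\mathbf k=(pr\otimes1)\mathbf k\in P\otimes P.\]
It suffices to show that $\mathbf k_P$ is nondegenerate in the fibre at $\kappa$. Indeed its inverse is then a perfect form on $P$ near $\kappa$, for which the operators defining $\E(K')$ are self-adjoint. So $M_x(K')$ is an orthogonal summand of the completion of $P$.

Fix $\epsilon<p^{-h}$. Since $\nu$ is compact and polynomials are dense, there is $D$ such that, for all $\kappa\in X$, the operator $\nu$ maps the unit ball of $\cA_\kappa$ to within $\epsilon$ of the polynomials of degree $\leq D$.

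The polynomials on $\overline N_1$ form a dual Verma module for the Lie algebra of $J$. The action depends polynomially on $d\kappa$, and is irreducible for generic $d\kappa$. The element $\Phi$ is the polynomial $1$. Taking a suitable minor, we obtain a nonzero polynomial $\Delta_{X,h}$ such that the submodule generated by $\Phi$ contains all polynomials of degree $\leq D$ whenever $\Delta_{X,h}(d\kappa)\neq0$. For such $\kappa$, these polynomials lie in the closed span $\cA'\subset\cA_\kappa$ of the $J$-translates of $\Phi$.

The function $\mathbf k(y,\cdot)$ is supported on the $J$-orbit of $\sigma y\sigma'$, and equals $\Phi$ there. So the closed span $\cS'$ of these functions in $\cS_\kappa(K')$ consists of the forms with $\phi_y\in\cA'$ for all $y$. It is stable under $U$, because $U\mathbf k(y,\cdot)=\sum_u\mathbf k(yuz_0,\cdot)$. By \eqref{Uformula}, the norm of $U$ on $\cS_\kappa(K')/\cS'$ is at most $\epsilon$. Therefore $P_\kappa\subset\cS'$, and the elements $pr(\mathbf k(y,\cdot))=\mathbf k_P(y,\cdot)$ span $P_\kappa$. This is the required nondegeneracy.
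\end{proof}

\subsection{good points}

Let $C$ be as in section \ref{galois}. Fix a neat level $K'\subset K$ with $K'^\dagger=K'$ which agrees with $K$ outside $S$. Let $\mathcal H_S$ be its Hecke algebra at the places of $S$ not dividing $p$. We call $x\in C$ \textit{good} if:

(a) $\E(K')\to\W$ is \'etale at $x$;

(b) condition \eqref{nondeg} holds for some $X$ and $h$;

(c) some $T=T^\dagger\in\mathcal H_S$ has distinct eigenvalues on the fibre of $M_x(K')$.

These conditions are open in the $p$-adic topology.

\begin{lem}
\label{good}
All points of $C$ outside a countable union of proper closed analytic subsets are good.
\end{lem}

\begin{proof}
For (a) this follows from (E1). For (b), let $X$ run through a countable cover of $\W$ and $h$ through the positive integers, and note that $\kappa\mapsto d\kappa$ is \'etale. For (c) it is enough to find one good point, because the discriminant of $T$ is then a nonzero meromorphic function on $C$, regular where (a) holds.

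By (E2) there is a classical point of very regular weight satisfying (a) and (b). By (E2) and (G3), the fibre there is a direct sum of pairwise non-isomorphic simple $\mathcal H_S$-modules, one for each automorphic representation that contributes.

Conjugation by $\sigma'$ carries every irreducible representation of $G(F_v^+)$ to its contragredient. This is \cite[Chapitre 4, II.1]{MVW}, and the theorem of Gelfand and Kazhdan at split places. So the simple summands are mutually orthogonal for the form of proposition \ref{pairing}. Choose an orthogonal basis in each of them. By the density theorem, some $T_1\in\mathcal H_S$ acts diagonally in the resulting basis, with distinct entries. Then $T_1^\dagger$ acts in the same way, and we take $T=T_1+T_1^\dagger$.
\end{proof}

\subsection{raising the level}

\begin{thm}
\label{raise}
Let $x\in C$ be good, let $l\notin S$, and let $\tau$ be a type at $l$. Suppose that at $x$
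\[f_\tau(\Fr_l)=0,\qquad df_\tau(\Fr_l)\neq0,\qquad f'_\tau(\Fr_l)\neq0.\]
Then $x$ lies on a component of $\E(K(l))$ which is new at $l$ of type $\tau$.
\end{thm}

\begin{proof}
We may assume that $x$ is $L$-rational. Put $\Lambda=\widehat O_{\W,\kappa(x)}=\widehat O_{C,x}$, with maximal ideal $\mathfrak n$. Let $\widetilde M$ be the module $M_x$ for the level obtained from $K'$ by taking the first principal congruence subgroup at $l$. It has a perfect form by proposition \ref{pairing}. Since $e_{K_l}$ is self-adjoint, the form is perfect on $M=e_{K_l}\widetilde M=M_x(K')$.

Let $T$ be as in (c). Then $M$ is an orthogonal sum of rank one eigenmodules $\Lambda a_i$ for $T$, and each $\langle a_i,a_i\rangle$ is a unit. The centre $\fZ$ preserves each $\Lambda a_i$. By (G4) it acts on $M$ by the scalars given by $B(\Fr_l)$.

\textit{Step 1: the form at Iwahori level.} Write $I=I_l$. The modules $e_I\widetilde M$ and $e_{I^\dagger}\widetilde M$ are in perfect duality. The map $e_{I^\dagger}:e_I\widetilde M\to e_{I^\dagger}\widetilde M$ is bijective, because the Hecke operator of the longest Weyl element is invertible. So the form is perfect on $e_I\widetilde M$.

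Let $z\in G(F_l^+)$ be diagonal, and suppose that $z^{-1}Iz$ has upper triangular part contained in $I$. If $\overline I$ is the lower unipotent part of $I$, then $e_Ize_I=e_{\overline I}ze_I$. As $\overline I\subset I^\dagger$, we get
\[e_{I^\dagger}\cdot e_Ize_I=e_{I^\dagger}ze_I.\]
The right side is fixed by $\dagger$. It follows that the operators $\theta_z=[IzI:I]^{1/2}e_Ize_I$ are self-adjoint on $e_I\widetilde M$. With their inverses they generate a Bernstein subalgebra $\Theta$, and $\fZ=\Theta^W$, where $W$ is the Weyl group.

The Satake parameter at $x$ is regular. If $\widehat\fZ$ is the completion of $\fZ$ there, then $\widehat\Theta=\Theta\otimes_\fZ\widehat\fZ$ is a product of copies of $\widehat\fZ$, indexed by the characters $\chi$ in a $W$-orbit. Let $e_\chi$ be the corresponding idempotents. They are self-adjoint, so the form is perfect on each $e_\chi e_I\widetilde M$.

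\textit{Step 2: the degeneracy map.} By hypothesis, exactly one of all the factors $1-\gamma/q_{\tau'}$ vanishes at $x$. It belongs to $f_\tau$, and it vanishes to first order. Choose $\chi$ so that the corresponding $\gamma$ is positive. Then the expansion $\mathbf c_\chi\in\widehat\fZ$ of $\mathbf c$ at $\chi$ is a unit times $f_\tau$, and it acts on $M$ by an element of $\mathfrak n\setminus\mathfrak n^2$. Put
\[M'=e_\chi e_I\widetilde M,\qquad i=e_\chi:M\longrightarrow M'.\]

Macdonald's formula \cite[Theorem 4.2]{Cas} says that
\[e_{K_l}\,t\,e_{K_l}=b\sum_{w\in W}w(\mathbf ct)\,e_{K_l}\]
for $t=\theta_z$, with a constant $b\neq0$. The $\theta_z$ span $\widehat\Theta$ over $\widehat\fZ$, so the formula also holds for $t=e_\chi$. Hence
\begin{equation}\label{gram}
\langle ia,ia'\rangle=\langle e_{K_l}e_\chi a,a'\rangle=b\,\mathbf c_\chi\langle a,a'\rangle\qquad(a,a'\in M).
\end{equation}

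\textit{Step 3: Ihara lemma.} We claim that $i$ is injective modulo $\mathfrak n$. Its kernel is stable under $T$, so otherwise $ia_j\in\mathfrak nM'$ for some $j$. Then $\langle ia_j,ia_j\rangle\in\mathfrak n^2$, which contradicts \eqref{gram}.

Thus $M^{new}=M'/iM$ is free over $\Lambda$, and the adjoint $i^*:M'\to M$ is surjective. Both maps commute with $\mathcal H_S$. By \eqref{gram}, $i^*$ induces a surjection $M^{new}\to M/\mathbf c_\chi M$. Let $e\in\mathcal H_S$ be the idempotent of the original level $K$. Since $x\in\E(K)$, we have $eM\neq0$. Therefore $eM^{new}$ is a nonzero free $\Lambda$-module. It is a Hecke subquotient of $M_x(K(l))$, so its support contains a branch of an irreducible component $C'$ of $\E(K(l))$ through $x$.

\textit{Step 4: the component is new.} Extend scalars to an algebraic closure of the fraction field of $\Lambda$. Consider a generalized eigenspace of $\fZ$ in $e_I\widetilde M$ on which $f_\tau$ is invertible. As $f'_\tau$ is also invertible, each simple subquotient is the module of Iwahori invariants of a full principal series. It contributes one dimension to $M$ and one to $M'$. So the injection $i$ is bijective on this eigenspace.

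Hence $f_\tau\in\fZ$ is nilpotent on $M^{new}$. By (G4), $f_\tau(\Fr_l)$ vanishes on $C'$.
\end{proof}

\section{Zeros of Hecke operators}
\label{zeros}

Let $C$ be as in section \ref{galois}. For a Berkovich point $\xi$ of $C$, put
\[\lambda(\xi)=\min_{t\in\m}\ord t(\xi)\in(0,1].\]
This is a continuous function, which is small when $\rho_\xi$ is near the boundary of the deformation space.

\subsection{weights near the boundary}

\begin{lem}
\label{weights}
For every $\delta>0$, the weights of the points with $\lambda(\xi)>\delta$ lie in an affinoid of $\W$.
\end{lem}

\begin{proof}
We may assume that $\delta$ is rational, and by density it is enough to treat rigid points $x$. The locus $\lambda\geq\delta$ in the generic fibre of $\Spf\T$ is an affinoid. For $v|p$ and $1\leq i\leq n$, let $\mathbf D$ be the $(\varphi,\Gamma)$-module of $\wedge^i\rho$ over it. We use the notation and results of \cite[\S2.2]{KPX}. For some $r_0$ the module has a model $\mathbf D^{r_0}$, and $\psi(\mathbf D^{r/p})\subset\mathbf D^r$ for $r\leq r_0$. On the Banach module $\mathbf D^{[r_0/p,r_0]}$, the operator norm of $\gamma-1$ tends to $0$ as $\gamma\to1$. Choose an open subgroup $\Gamma'\subset\Gamma$ on which this norm is at most $p^{-1}$.

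Let $a\in\mathbf D_x$ be the eigenvector of (G2), with $\varphi a=\alpha a$ and $\gamma a=\eta(\gamma)a$. Since $a=\alpha^j\psi^ja$ for all $j$, it lies in $\mathbf D_x^{r_0}$. Its image in $\mathbf D_x^{[r_0/p,r_0]}$ is nonzero. Hence $|\eta(\gamma)-1|\leq p^{-1}$ for $\gamma\in\Gamma'$.

By (G2), it follows that $|\kappa(x)-1|\leq p^{-1}$ on an open subgroup of $T_0$ which does not depend on $x$. This condition defines an affinoid in $\W$.
\end{proof}

\subsection{a Phragm\'en--Lindel\"of principle}

\begin{thm}
\label{PL}
Let $Z\subset C$ be an irreducible closed analytic subset of positive dimension. Let $\Omega$ be a compact metric space with a finite Borel measure $\mu$, and let $\omega\mapsto f_\omega$ be a continuous map $\Omega\to\m$. Suppose that there is a constant $b$ such that
\[\int_\Omega\ord f_\omega(\xi)\,d\mu\leq b\,\lambda(\xi)\]
for all Berkovich points $\xi$ of $Z$. Then $f_\omega$ has a zero on $Z$ for almost every $\omega$.
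\end{thm}

\begin{proof}
Let $\Omega'$ be the set of $\omega$ for which $f_\omega$ has no zero. It is a Borel set, since invertibility on a given affinoid is an open condition. Fix a rigid point $x_0\in Z$, a number $\delta>0$ and an integer $h>\ord U(x_0)$.

The space $Z$ lies over one component of $\W$, which is an open unit polydisc with coordinates $w_i$. By lemma \ref{weights}, after enlarging $L$ there is a nonzero $a\in L$ with $\max|w_i(x_0)|\leq|a|<1$ such that $\lambda\leq\delta$ wherever $\max|w_i|=|a|$. By (E1),
\[Y=\{\xi\in Z:\ |w_i|\leq|a|\text{ for all }i,\ \ -1\leq\ord U\leq h\}\]
is an affinoid containing $x_0$. It is finite over the product of a polydisc and an annulus. Let $\xi_1,\dots,\xi_m$ be its Shilov boundary.

The reduction of $Y$ is finite over the reduction of this product \cite[6.3.5]{BGR}. The coordinate ring of the latter is generated by the residues of $w_i/a$, $pU$ and $p^h/U$. Each $\xi_j$ reduces to the generic point of a component \cite[2.4.4]{Ber}, which has positive dimension because $Y$ has no isolated points. So one of these functions has absolute value $1$ at $\xi_j$, and it cannot be $pU$. Thus for each $j$,
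\begin{equation}\label{boundary}
\lambda(\xi_j)\leq\delta\qquad\text{or}\qquad\ord U(\xi_j)=h.
\end{equation}

For $u\in O(Y)^\times$ consider the vector $(\ord u(\xi_j)-\ord u(x_0))_j\in\R^m$. These vectors form a group, which misses the open positive orthant by the maximum principle. Its rational span misses the orthant, and hence so does its real span. By separation there are $m_j\geq0$ with $\sum m_j=1$ such that
\begin{equation}\label{jensen}
\ord u(x_0)=\sum_jm_j\ord u(\xi_j)\qquad\text{for all }u\in O(Y)^\times.
\end{equation}

Take $u=U$ in \eqref{jensen}. Since $\ord U\geq0$, the points with $\ord U(\xi_j)=h$ have total mass at most $\ord U(x_0)/h$. Now take $u=f_\omega$ and integrate over $\Omega'$. By \eqref{boundary},
\[\mu(\Omega')\lambda(x_0)\leq\int_{\Omega'}\ord f_\omega(x_0)\,d\mu\leq b\sum_jm_j\lambda(\xi_j)\leq b\Big(\delta+\frac{\ord U(x_0)}h\Big).\]
Letting $\delta\to0$ and $h\to\infty$ gives $\mu(\Omega')=0$.
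\end{proof}

We shall check the hypothesis by means of the following lemma. For $t\in\m$, a \textit{random $t$-adic element} is a sum $\sum_{j\geq0}a_jt^j\in\T$ with independent digits $a_j$, uniformly distributed in $\{0,\dots,p-1\}$.

\begin{lem}
\label{digits}
Let $Q$ be a polynomial of degree $\leq D$ in $m$ variables over the valuation ring of a point $\xi$, with nonzero reduction. If $u_1,\dots,u_m$ are independent random $t$-adic elements, then the mean of $\ord Q(u_1(\xi),\dots,u_m(\xi))$ is at most $mD\ord t(\xi)$.
\end{lem}

\begin{proof}
Put $\eta=\ord t(\xi)$, which we may assume finite. Two $t$-adic elements whose digits first differ at the $j$-th place differ at $\xi$ by an element of valuation $j\eta$. So for any integral $a$ in a valued extension field, the probability that $\ord(u(\xi)-a)>j\eta$ is at most $p^{-j-1}$. The mean of $\ord(u(\xi)-a)$ is therefore at most $\eta$.

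A nonzero polynomial in one variable factors as $a_0\prod(u-a_i)\prod(1-a_j'u)$ with $|a_i|\leq1$ and $|a_j'|<1$, where $\ord a_0$ is the least valuation of a coefficient. Its mean valuation is at most $\ord a_0+D\eta$. In general, regard $Q$ as a polynomial in $u_m$, and apply induction to a coefficient with nonzero reduction.
\end{proof}

\begin{cor}
\label{bezout}
If $r\leq nd$, then Haar-almost every $(f_1,\dots,f_r)\in\m_R^r$ has a common zero on $C$.
\end{cor}

\begin{proof}
We may replace $\m_R$ by its quotient $\m$. Given $\xi$, choose $t\in\m$ with $\ord t(\xi)=\lambda(\xi)$. Haar measure on $\T$ is unchanged by adding a random $t$-adic element. Lemma \ref{digits}, applied to $Q(u)=f(\xi)+u$, gives $\int_\T\ord f(\xi)\,df\leq\lambda(\xi)$. So theorem \ref{PL} applies with $\Omega=\m$, for every $Z$.

A nonempty zero locus of one function on $Z$ has dimension at least $\dim Z-1$. The tuples with no common zero form a Borel set, and we conclude by induction and Fubini's theorem.
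\end{proof}

\subsection{averaging over the Galois group}

From now on $\rb$ has large image. Let $\cG'$ be the closure of the commutator subgroup of $\cG_F$. Then $\rho(\cG')$ is a closed subgroup of $SL_n(\T)$ with residual image $SL_n(k)$.

For $p\geq7$ and $p\nmid n$, Arias-de-Reyna and B\"ockle \cite[Theorem 1.1(a)]{AB} prove the following. If $\T'$ is a complete noetherian local $W(k)$-algebra with residue field $k$, then a closed subgroup of $SL_n(\T')$ which maps onto $SL_n(k)$ is conjugate to $SL_n(\T_0)$ for a closed local $W(k)$-subalgebra $\T_0$. We apply this to the preimage $\T'$ of $k$ in $\T$. After conjugating $\rho$,
\[\rho(\cG')=SL_n(\T_0).\]
Let $\m_0$ be the maximal ideal of $\T_0$. For $g'\in\cG'$ we have
\begin{equation}\label{translate}
A(g'g)=\rho(g')A(g),\qquad q(g'g)=q(g).
\end{equation}

\begin{prop}
\label{mean}
Let $Z\subset C$ be a closed analytic subset on which $\det\rho$ is constant. There is a constant $b$ such that, for all Berkovich points $\xi$ of $Z$,
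\[\int_{\cG_\tau}\ord f_\tau(g)(\xi)\,dg\leq b\,\lambda(\xi).\]
\end{prop}

\begin{proof}
We first compare $\m$ with $\m_0$. For $g\in\cG_F$, the matrix $\rho(g)$ normalizes $SL_n(\T_0)$, and hence its additive span $M_n(\T_0)$. Automorphisms of a matrix algebra over a local ring are inner, so $\rho(g)\in\T^\times GL_n(\T_0)$. Let $\langle\cdot\rangle$ denote the projection from $\T^\times$ to $1+\m$. Taking determinants and using $p\nmid n$, we get
\[\rho(g)\in O^\times\,\langle\det\rho(g)\rangle^{1/n}\,GL_n(\T_0).\]
As $\T$ is generated by traces, $\m$ is generated by $\m_0$, a uniformizer of $O$, and the elements $\langle\det\rho(g)\rangle-1$. The last two kinds of generators are constant on $Z$. So $\lambda=\min(\lambda_0,b_0)$ on $Z$, where $\lambda_0(\xi)=\min_{t\in\m_0}\ord t(\xi)$ and $0<b_0\leq1$ is a constant. Since $p\in\m_0$ we have $\lambda_0\leq1$, and therefore $\lambda_0\leq\lambda/b_0$.

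Choose a product $s(u)$ of elementary matrices with entries $u_1,\dots,u_m$ which represents every element of $SL_n$ over any field. For fixed $g$ and $\xi$, put
\[Q(u)=P_\tau\big(s(u)A(g)(\xi),q(g)\big).\]
This is a polynomial with integral coefficients, of degree bounded by a number $D$ depending only on $n$. Its reduction is nonzero. Indeed, over any algebraically closed field and for $q\neq0$, the function $P_\tau(\cdot,q)$ is invariant under scalars, and is not identically zero on diagonal matrices (split case) or antidiagonal matrices (inert case).

Choose $t\in\m_0$ with $\ord t(\xi)=\lambda_0(\xi)$, and let the $u_i$ be random $t$-adic elements. Then $s(u)\in\rho(\cG')$. By \eqref{translate} and the invariance of Haar measure, the integral is unchanged when $A(g)$ is replaced by $s(u)A(g)$. Averaging over $u$ first, lemma \ref{digits} bounds it by $mD\lambda_0(\xi)\leq mD\lambda(\xi)/b_0$.
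\end{proof}

\subsection{simple zeros}

\begin{lem}
\label{squarefree}
If $q\in\Z_p^\times$ is not a root of unity, then $P_\tau(\cdot,q)$ is squarefree and prime to $P_\tau'(\cdot,q)$ in the coordinate ring of $GL_n$ over $\overline\Q_p$.
\end{lem}

\begin{proof}
In the split case, let $GL_n$ act by $A\mapsto sAs^{-1}$, and let $\mathcal T$ be the set of invertible diagonal matrices. In the inert case, let it act by $A\mapsto sA\,{}^ts$, and let $\mathcal T$ be the set of invertible antidiagonal matrices. The functions $P_\tau$ and $P'_\tau$ are invariant. The union of the orbits through $\mathcal T$ is dense, since it contains every $A$ for which $B$ has distinct eigenvalues.

In terms of the entries $a_i$ of a matrix in $\mathcal T$, we have $\alpha_i=a_i$ or $\beta_i=\pm a_i/a_{n+1-i}$. The table in section \ref{types} shows that the assertion holds for the restrictions to $\mathcal T$.

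Suppose that an irreducible $Q$ is a repeated factor of $P_\tau$, or a common factor of $P_\tau$ and $P_\tau'$. Then $Q|_{\mathcal T}$ is a unit, that is, a constant times a monomial in the $a_i$. As $GL_n$ is connected, $Q$ transforms by a character of $GL_n$. Applying this to the monomial matrices which preserve $\mathcal T$, we see that all exponents of the monomial are equal. By density, $Q$ is a constant times a power of the determinant. This is a unit, a contradiction.
\end{proof}

\begin{prop}
\label{cut}
Let $Z\subset C$ be irreducible, closed and of positive dimension, with $\det\rho$ constant on $Z$. Let $\Sigma_1,\Sigma_2,\dots$ be closed analytic subsets of $C$ which do not contain $Z$. For almost every $g\in\cG_\tau$ with $f_\tau(g)\in\m$, the zero locus of $f_\tau(g)$ in $Z$ has an irreducible component $Z'$ of dimension $\dim Z-1$ such that:

(1) $Z'$ is contained in no $\Sigma_i$;

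(2) at some point of $Z'$ the space $Z$ is smooth, $d(f_\tau(g)|_Z)\neq0$ and $f_\tau'(g)\neq0$.
\end{prop}

\begin{proof}
The zero locus is nonempty for almost every such $g$, by theorem \ref{PL} and proposition \ref{mean}.

Add the singular locus of $Z$ to the $\Sigma_i$. Choose a point of $Z$, and a point on each of the countably many irreducible components of the sets $Z\cap\Sigma_i$. The integrals in proposition \ref{mean} are finite, so almost every $f_\tau(g)$ is nonzero at all these points. Every component of its zero locus then has dimension $\dim Z-1$ and satisfies (1).

It remains to prove that almost surely every component satisfies (2). If this fails, the common zero locus of $f_\tau(g)$ and $f'_\tau(g)\,df_\tau(g)$ in the smooth locus $Z^{sm}$ has dimension at least $\dim Z-1$ at some point. By semicontinuity of dimension, the set of such $g$ is $\sigma$-compact, and hence measurable. By \eqref{translate} and Fubini's theorem, we may therefore fix $g$, with $q=q(g)$ not a root of unity, and treat the matrices $sA(g)$ for almost every $s\in SL_n(\Z_p)$.

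Let $P^\flat$ be the product of the distinct irreducible factors of $(P_\tau P_\tau')(\cdot,q)$, and put
\[H(x,s)=P^\flat(sA(g)(x)).\]
By lemma \ref{squarefree}, it suffices to show that for almost every $s$ the function $H(\cdot,s)$ has reduced zero locus on $Z^{sm}$. The function $P^\flat$ is homogeneous, and $(x,s)\mapsto sA(g)(x)$ is a submersion to $PGL_n$, already in the variable $s$. So $H$ has reduced zero locus on $Z^{sm}\times SL_n$, and $H(\cdot,s)\not\equiv0$ for almost every $s$.

Consider a pair $(x_1,s_1)$ with $H(\cdot,s_1)\not\equiv0$. In suitable coordinates $(x',t)$ at $x_1$, Weierstrass preparation writes $H$, on a polydisc around $(x_1,s_1)$, as a unit times a monic polynomial in $t$. Its discriminant $\Delta(x',s)$ is not identically zero. If $\Delta(\cdot,s)\not\equiv0$, then $H(\cdot,s)$ is reduced on this polydisc. The remaining $s$ lie in the zero set of a nonzero power series, which has measure zero in $SL_n(\Z_p)$.

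There are only countably many finite extensions $L'/L$, and each $Z^{sm}(L')\times SL_n(\Z_p)$ is second countable. So countably many such polydiscs cover all the pairs $(x_1,s_1)$, and the proposition follows.
\end{proof}

\section{Applications}
\label{applications}

\subsection{existence of intersection points}

The density of a set of $r$-tuples of primes means its limiting proportion among the tuples all of whose norms are below a growing bound. Let $\mathcal X$ be the rigid space of characters $\eta$ of $\cG_F$ with $\eta\eta^c=\varepsilon^{n(1-n)}$. It has dimension $d$ by class field theory, and $\det\rho$ maps $C$ to $\mathcal X$.

\begin{thm}
\label{main}
Let $C$ be an irreducible component of $\E(K)$ whose residual representation has large image, and let $\Sigma\subsetneq C$ be a closed analytic subset. Let $\tau_1,\dots,\tau_r$ be types, with $1\leq r\leq(n-1)d$. Consider tuples $(l_1,\dots,l_r)$ of primes outside $S$, with $l_i$ split or inert according to $\tau_i$. Outside a set of tuples of density zero, the following are equivalent:

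(1) for each $i$, $\rb$ satisfies the level raising congruence of type $\tau_i$ at $l_i$;

(2) there is a point $x\in C\setminus\Sigma$ which, for each $i$, lies on a component of $\E(K(l_i))$ that is new at $l_i$ of type $\tau_i$.
\end{thm}

\begin{proof}
If (2) holds, then $f_{\tau_i}(\Fr_{l_i})$ vanishes at $x$, so it is not a unit of $\T$. This gives (1), for every tuple.

For the converse, let $\Omega_i$ be the open and closed set of $g\in\cG_{\tau_i}$ with $f_{\tau_i}(g)\in\m$. For $(g_i)\in\prod\Omega_i$, write $f_i=f_{\tau_i}(g_i)$ and $f'_i=f'_{\tau_i}(g_i)$. Call $(g_i)$ \textit{transversal} if there is a good point $x\in C\setminus\Sigma$ at which
\[f_1=\dots=f_r=0,\qquad df_1\wedge\dots\wedge df_r\neq0,\qquad f_1'\cdots f_r'\neq0.\]
The transversal tuples form a set which is stable under conjugation in each variable. It is open by the implicit function theorem. We claim that it has full measure.

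Start with the countable family consisting of $\Sigma$ and the subsets of lemma \ref{good}. By Baire's theorem some point of $C$ lies in none of them. Let $Z_0$ be an irreducible component, through this point, of a fibre of $C\to\mathcal X$. Then $\dim Z_0\geq(n-1)d$.

Suppose that $j<r$ and that we have found $g_1,\dots,g_j$ and an irreducible $Z_j\subset Z_0$ of codimension $j$, contained in no member of the family, on which $f_1,\dots,f_j$ vanish. Suppose also that the family includes the locus
\[\Sigma^{(j)}=C^{sing}\cup\{f_1'\cdots f_j'\,df_1\wedge\dots\wedge df_j=0\}.\]
For almost every $g_{j+1}\in\Omega_{j+1}$, proposition \ref{cut} gives a subset $Z_{j+1}\subset Z_j$. At a general point of $Z_{j+1}$, the forms $df_1,\dots,df_j$ are independent and vanish on the tangent space of $Z_j$, while $df_{j+1}$ does not vanish on it. Also $f'_1\cdots f'_{j+1}\neq0$ there. So $Z_{j+1}\not\subset\Sigma^{(j+1)}$, and we add $\Sigma^{(j+1)}$ to the family.

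After $r$ steps, a point of $Z_r$ outside all members of the family shows that $(g_i)$ is transversal. The claim follows from Fubini's theorem.

The remaining tuples in $\prod\Omega_i$ form a closed set of measure zero which is stable under conjugation. Such a set lies in open and closed conjugation-stable sets of arbitrarily small measure. By the Chebotarev density theorem, the tuples of primes with $(\Fr_{l_i})$ in this set have density zero. For every other tuple satisfying (1), theorem \ref{raise} applies at the point $x$ for each $l_i$.
\end{proof}

The points obtained are not classical, by purity. Theorem \ref{raise} also applies at all nearby zeros of $f_i$, so $C$ meets the new locus at $l_i$ along a divisor.

\begin{cor}
Let $F^+=\Q$ and $n=3$, and let $C$ be as above. For all inert primes $l$ with $T_l\equiv l(l^3+1)\pmod\m$, outside a set of density zero, $C$ has a point with $T_l=l(l^3+1)$ which lies on a component whose classical points are Steinberg at $l$.
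\end{cor}

\begin{proof}
We have $T_l=l^2(\beta_1+\beta_1^{-1})+l-1$, so for type II
\[l^4f_\tau=l(l^3+1)-T_l.\]
When this vanishes, the tempered constituent of the principal series is the Steinberg representation. Now apply theorem \ref{main}.
\end{proof}

\begin{rem}
For type III we have $l^3f_\tau=T_l+l^3+1$. So the eigenvalue $-(l^3+1)$ also gives intersection points, which were not expected in \cite[\S5.3]{Zhao}. The classical points of the second component then have vectors fixed by the special, non-hyperspecial maximal compact subgroup. That component counts as old in the terminology of \cite{Zhao}.
\end{rem}

\subsection{chains of Hida families}

A component is \textit{ordinary} if $\ord U=0$ on it. The ordinary locus is open and closed in $\E(K)$, and is the generic fibre of Hida's Hecke algebra. At $v|p$ the Galois representation on it is triangular, with diagonal characters $\chi_{v,1},\dots,\chi_{v,n}$ given by the weight and the $U_z$. Suppose that $\rb$ is absolutely irreducible and that, for each $v$, the reductions $\overline\chi_{v,i}$ are distinct. Then the corresponding local factor of Hida's algebra is a quotient of the ordinary polarized deformation ring. See \cite{Ger} for these facts.

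Let $\ad^0$ be the trace zero adjoint representation of $\rb$, with $c$ acting by $Y\mapsto-\Xi\,{}^tY\,\Xi^{-1}$. Call a place $v\nmid p$ \textit{bad} if it ramifies in $F$ or $K_v$ is not hyperspecial.

\begin{thm}
\label{chain}
Let $p>2n^2$. Let $C$ and $C'$ be ordinary components of $\E(K)$ with the same $\rb$ and the same $\overline\chi_{v,i}$, whose determinants lie in the same connected component of $\mathcal X$. Suppose that $\rb$ has large image, and that

(1) $\overline\chi_{v,i}/\overline\chi_{v,j}\neq1,\overline\varepsilon$ for $v|p$ and $i\neq j$;

(2) $H^0(F_v^+,\ad^0(1))=0$ for every bad $v$.

\noindent Then there are split primes $l_1,\dots,l_s$ and ordinary components
\[C=C_0,\ C_1,\ \dots,\ C_s=C'_s,\ \dots,\ C'_1,\ C_0'=C'\]
of $\E(K(l_1)\cdots(l_s))$, each of which meets the next. In particular, $C$ and $C'$ lie in the same connected component.
\end{thm}

The data which $C$ and $C'$ are required to share are constant on connected components, so this requirement is necessary.

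\begin{proof}
We use Ramakrishna's method \cite{Ram}, in the form of \cite[\S2.6]{CHT}. Call a split prime $l\notin S$ \textit{auxiliary} if $q\not\equiv1\pmod p$, the eigenvalues of $\rb(\Fr_l)$ are distinct, and exactly one of their ratios is $q$. Write $f$ for the function $f_\tau$ of split type. For a finite set $Q$ of auxiliary primes, let $R_Q$ classify the polarized deformations of $\rb$ which are ordinary with residual characters $\overline\chi_{v,i}$, are unramified outside $p$, $Q$ and the bad places, and satisfy $f(\Fr_l)=0$ for $l\in Q$.

\textit{Step 1: the tangent space.} With the determinant fixed, the tangent space is a Selmer group $H^1_Q$ for $\ad^0$, with local conditions $\mathcal L_v$. Let $H^1_{Q^\perp}$ be the dual Selmer group, and put $h^0_v=\dim H^0(F_v^+,\ad^0)$.

At $v|p$, the condition is $H^1$ of the triangular subalgebra of $\ad^0$. By (1) it has dimension $h_v^0+n(n+1)/2-1$. At a bad place, (2) gives $\dim\mathcal L_v=h_v^0$. At $l\in Q$, the local $H^1$ has dimension $n$ and $h^0_l=n-1$. The condition $\mathcal L_l$ is a hyperplane, different from the hyperplane of unramified classes. At a real place, $h_v^0=n(n-1)/2$. The Greenberg--Wiles formula gives
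\[\dim H^1_Q-\dim H^1_{Q^\perp}=(n-1)d.\]

\textit{Step 2: if $H^1_{Q^\perp}\neq0$, a positive density of auxiliary primes lower its dimension.} Choose $g_0\in\cG_F$ such that $q(g_0)$ generates $\F_p^\times$, and let $q_0\in\F_p^\times$ be the reduction of $q(g_0)^n$. Its order is at least $2n$. Multiplying $g_0^n$ by elements of $\cG'$, we obtain elements $g$ with $q(g)\equiv q_0$ and with any prescribed projective image in $PSL_n(k)$.

Put $F_1=F(\ad\rb,\zeta_p)$. Take first the projective image to be trivial. This shows that $\ad^0$ and $\ad^0(1)$ have no common subquotient over $\F_p$, and that $H^1(F_1/F^+,\ad^0(1))=0$. Also $H^1(F_1/F^+,\ad^0)=0$, because $H^1(SL_n(k),\mathfrak{sl}_n)=0$ \cite[\S3]{AB}. Now take $g$ with projective image
\[\diag(1,q_0,q_0^3,q_0^5,\dots,q_0^{2n-3}).\]
It has the properties required of the Frobenius of an auxiliary prime.

Let $\phi\in H^1_Q$ and $\psi\in H^1_{Q^\perp}$ be nonzero. Over $F_1$ they become nonzero homomorphisms which cut out linearly disjoint fields. Their images span $\ad^0$ and $\ad^0(1)$, by irreducibility. We can therefore multiply $g$ by an element fixing $F_1$ so that two conditions hold: the distinguished root is nonzero on the diagonal part of $\phi(g)$, and $\psi(g)\notin(g-1)\ad^0(1)$. By Chebotarev, a positive density of auxiliary primes $l$ satisfy $\phi|_l\notin\mathcal L_l$ and $\psi|_l\neq0$. For these $\psi|_l\notin\mathcal L_l^\perp$, since this line is not the unramified line.

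Impose at such an $l$ the condition $\mathcal L_l\cap H^1_{ur}$. This removes $\phi$ from the Selmer group, so by the Greenberg--Wiles formula the dual Selmer group does not grow. Hence $H^1_{(Q\cup\{l\})^\perp}$ is a subspace of $H^1_{Q^\perp}$, and it does not contain $\psi$.

\textit{Step 3: the two chains.} Suppose that $C_j$ and $C_j'$ have been constructed, that they are new at all primes of $Q=\{l_1,\dots,l_j\}$, and that $H^1_{Q^\perp}\neq0$. On each of them, the locus where $\rho$ is unramified at some prime of $Q$ is a proper closed subset. Apply theorem \ref{main} to both components, with these loci as $\Sigma$. The two exceptional sets have density zero, so Step 2 provides a prime $l_{j+1}$ outside both.

We obtain components $C_{j+1}$ and $C'_{j+1}$ which are new at $l_{j+1}$ and meet $C_j$ and $C_j'$ respectively. They are ordinary, with the same $\rb$, the same $\overline\chi_{v,i}$ and the same component of $\mathcal X$. At each $l\in Q$, inertia acts unipotently on them. It acts nontrivially at the intersection point, and hence on a dense open set. Therefore $f(\Fr_l)$ vanishes identically, and both components are still new at $l$.

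\textit{Step 4: the chains meet.} After finitely many steps $H^1_{Q^\perp}=0$. Let $\Gamma^-$ be the minus part of the Galois group of the maximal abelian pro-$p$ extension of $F$ unramified outside $p$ and the bad places. Allowing ramification at $Q$ does not change it. As $p\nmid n$, every deformation is uniquely the twist, by a character of $\Gamma^-$, of a deformation with a fixed determinant. By Step 1, $R_Q$ is thus a quotient of
\[O[[\Gamma^-]][[t_1,\dots,t_{(n-1)d}]].\]
The generic fibre of this ring is a disjoint union of open polydiscs of dimension $nd$, distinguished by the component of $\mathcal X$ containing the determinant. The Hecke algebra is a quotient of the deformation ring, so $C_s$ and $C_s'$ are closed subspaces of the same polydisc. Both have dimension $nd$. Hence $C_s=C_s'$.
\end{proof}

\subsection{further questions}

Theorem \ref{main} leaves open whether the exceptional set of primes is empty. On a Hida family this asks whether $f_\tau(\Fr_l)$ can be a non-unit which divides a power of $p$, a question similar to the vanishing of a $\mu$-invariant. Averaging over the Galois group says nothing about an individual prime. For $r\geq2$, we have also not shown that a single component through $x$ is new at all the $l_i$.

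The splitting of $p$ is used in an essential way in lemma \ref{weights}. Apart from that lemma, the proof of theorem \ref{PL} uses only that the eigenvariety is finite over $\W\times\mathbb G_m$ and that $U$ is power-bounded. It would be interesting to extend theorem \ref{chain} to positive slope, where the connected components of the local trianguline variety provide a further invariant.

\end{document}
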